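\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\subset}{\subseteq}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KL}{KL}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\title[Four variables in every dimension]{Roth's theorem for four variables, with nearly optimal bounds in high dimensions}
\author{Claude}
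\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of $\{1,\ldots,N\}^d$ with no solution to $x+y+z=3w$ in distinct elements has density at most
\[ 8\exp\left(-c\min\left\{\frac{\log N}{\log\log N},\ \frac{(d\log N)^{1/3}}{(\log\log N)^{2/3}}\right\}\right), \]
where $c>0$ is absolute. For $d=1$ this raises the exponent in the theorem of Schoen and Sisask to $1/3$, up to a power of $\log\log N$. For $(\log N)^2\leq d\leq N$ it matches Behrend's spheres, up to a factor $O(\log\log N)$ in the exponent.

We also give a counting version, and both results hold for every translation invariant equation in at least four variables.
\end{abstract}

\maketitle

\parindent 0mm
\parskip 3mm

\section{Introduction}

How dense can a subset of a box $[N]^d=\{1,\ldots,N\}^d$ be if it has no solutions to a translation invariant equation
\begin{equation}\label{eqn:gen}
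c_1x_1+\cdots+c_kx_k=0,\qquad c_i\in\Z\setminus\{0\},\quad c_1+\cdots+c_k=0?
\end{equation}
We study this for $k\geq4$, the model case being $x+y+z=3w$. A set is called \emph{solution-free} if it has no solution in distinct elements. We begin with the integers and then let the dimension grow.

\subsection*{Roth-type results}

Roth \cite{roth} proved that subsets of $[N]$ without three-term progressions have size $o(N)$. Behrend \cite{behrend} constructed such sets of density $\exp(-O(\log N)^{1/2})$, and his construction also avoids $x+y+z=3w$. Upper bounds of the same shape were obtained for six variables by Schoen and Shkredov \cite{schoen-shkredov}, and then for four.

\begin{theorem}[Schoen--Sisask \cite{SS}]\label{thm:SS}
If $A\subset[N]$ has only constant solutions to $x+y+z=3w$, then $\abs{A}\leq N\exp(-c(\log N)^{1/7})$.
\end{theorem}

The journal version of \cite{SS} has the exponent $1/5$, and Ko\'sciuszko \cite{kosciuszko} proved a counting version. For three-term progressions, bounds of this shape are due to Kelley and Meka \cite{KM}, with exponent $1/12$. This was raised to $1/9$ by Bloom and Sisask \cite{BS} and to $1/6-o(1)$ by Raghavan \cite{raghavan}.

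Our main result is the following. Constants may depend on the coefficients in \eqref{eqn:gen}, but never on the dimension.

\begin{theorem}\label{thm:main}
Let $k\geq4$, $N\geq16$ and $d\geq1$. If $A\subset[N]^d$ is solution-free for \eqref{eqn:gen}, then
\[ \abs{A}\leq8N^d\exp\left(-c\min\left\{\frac{\log N}{\log\log N},\ \frac{(d\log N)^{1/3}}{(\log\log N)^{2/3}}\right\}\right). \]
\end{theorem}

\begin{corollary}\label{cor:ints}
If $N\geq 16$ and $A\subset[N]$ is solution-free for $x+y+z=3w$, then
\[ \abs{A}\leq8N\exp\left(-c\,\frac{(\log N)^{1/3}}{(\log\log N)^{2/3}}\right). \]
\end{corollary}

We have not been able to reach Behrend's exponent $1/2$ in dimension one. In high dimensions, however, the gap almost closes.

\subsection*{High-dimensional boxes}

Write $\delta(N,d)$ for the largest density of a subset of $[N]^d$ that is solution-free for $x+y+z=3w$. Expansion in base $N$ is an affine bijection from $[N]^d$ to $[N^d]$, so
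\begin{equation}\label{eqn:digits}
\delta(N^d,1)\leq\delta(N,d).
\end{equation}
An upper bound for a box is therefore a stronger statement than the same bound for an interval with as many points.

\begin{corollary}\label{cor:high}
If $N\geq16$ and $(\log N)^2\leq d\leq N$, then
\[ N^{-3}\leq\delta(N,d)\leq8N^{-c/\log\log N}. \]
\end{corollary}

In terms of the number of points $n=N^d$, Theorem \ref{thm:main} gives
\[ \delta(N,d)\leq\exp\big(-(\log n)^{1/3-o(1)}\big)\qquad\text{whenever }d\leq(\log n)^{2/3}. \]
For this strengthened form of Theorem \ref{thm:SS} the exponent $1/3$ is best possible. More generally, if $d=(\log n)^{\beta+o(1)}$ with $2/3\leq\beta<1$ fixed, then Corollary \ref{cor:high} and Theorem \ref{thm:main} determine the exponent:
\[ \delta(N,d)=\exp\big(-(\log n)^{1-\beta+o(1)}\big). \]

We deduce Theorem \ref{thm:main} from a lower bound on the number of solutions.

\begin{theorem}\label{thm:count}
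Let $k\geq4$, let $A\subset[N]^d$ have density at least $\alpha>0$, and put $L=\log(8/\alpha)$. Then the number of solutions to \eqref{eqn:gen} in $A$ is at least
\[ \exp\big(-C(d+L^2\log L)\,L\log(dL)\big)\,N^{(k-1)d}. \]
\end{theorem}

When $d\geq L^2\log L$ the exponent is $O(dL\log d)$. For $x+y+z=3w$ and small $\alpha$, spherical shells show that it cannot be smaller than a multiple of $dL$; see Proposition \ref{prop:spheres}.

\subsection*{The method}

The main step is to show that if two sets of density $e^{-L}$ have no efficient density increment, then their convolution is close to uniform in $L^1$. Here an increment by a factor $K$ is efficient if it adds rank $O(L\log L\cdot\log K)$ to a Bohr set. To prove this we repeatedly add noise to the two summands. Each step gains entropy, and it moves the distribution of the sum by an amount proportional to the gain. The noise is found by a short variational argument.

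Several ideas are borrowed. Combining probabilistic almost-periodicity \cite{CS} with Chang's theorem is due to Sanders \cite{sanders:bogolyubov}, and \cite{SS} applied this to four variables. Our noise is an entropic relative of the random almost-periods of Fei \cite{fei}. Minimising an entropy functional and comparing the minimiser with its fibres is a device of Gowers, Green, Manners and Tao \cite{GGMT}. Applying Chang's theorem to almost-periods of the square root of a distribution is done by Hosseini, Kelley and Lovett \cite{HKL} and by Polcyn, Reiher and Schoen \cite{PRS}. The closest earlier results are those of \cite{fei,HKL}, which give $L^1$-almost-periods of two-fold convolutions in codimension $O(L^3)$; in $\F_2^n$, \cite{HKL} obtains $O(L^2)$ for four-fold convolutions. Working with a set that has no efficient increment follows \cite{KM}, and the use of Bohr sets at two scales follows Bourgain \cite{bourgain}.

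Sections \ref{section:notation} and \ref{section:Bohr} collect the facts we need about entropy and Bohr sets. Section \ref{section:ap} constructs the noise and Section \ref{section:mix} proves the result on convolutions. We count solutions in Section \ref{section:inc}, deduce the theorems above in Section \ref{section:boxes}, and discuss what remains open in Section \ref{section:remarks}.

\section{Notation and preliminaries}\label{section:notation}

Throughout, $G$ is a finite abelian group and logarithms are natural. The letters $c$ and $C$ denote positive constants that may change from line to line. They are absolute in Sections \ref{section:Bohr}--\ref{section:mix}, and may depend on the equation afterwards.

\subsection*{Convolutions}
For a non-empty set $S$ and functions $f,g$ on $G$ we write
\[ \mu_S=1_S/\abs{S},\qquad\norm{f}_p^p=\sum_x\abs{f(x)}^p,\qquad f*g(x)=\sum_yf(y)g(x-y). \]
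The \emph{density of $A$ on $S$} is $\abs{A\cap S}/\abs{S}$, and $m\cdot S=\{ms:s\in S\}$. The Fourier transform is $\widehat f(\gamma)=\sum_xf(x)\overline{\gamma(x)}$, so that $\norm{f}_2^2=\E_\gamma\abs{\widehat f(\gamma)}^2$.

\subsection*{Entropy}
We write $p_X$ for the distribution of a random variable $X$. We use $H$ for Shannon entropy, $I$ for mutual information and $\KL$ for relative entropy; see \cite{CT} for their basic properties. If $X$ takes values in $S$, then
\[ H(X)\geq-\log\norm{p_X}_\infty\quad\text{and}\quad\log\abs{S}-H(X)=\KL(p_X\,\|\,\mu_S)\geq0. \]
If $X$ and $T$ are independent and $G$-valued, then
\begin{equation}\label{eqn:info}
I(T;X+T)=H(X+T)-H(X)=\sum_tp_T(t)\KL(p_{X+t}\,\|\,p_{X+T}).
\end{equation}
For any distributions $p,q$ we have
\begin{equation}\label{eqn:pinsker}
\norm{p-q}_1^2\leq2\KL(p\,\|\,q),\qquad\norm{\sqrt p-\sqrt q}_2^2\leq\KL(p\,\|\,q).
\end{equation}
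The first is Pinsker's inequality. The second holds because Jensen's inequality gives $\KL(p\,\|\,q)\geq-2\log\sum\sqrt{pq}\geq2-2\sum\sqrt{pq}$.

Finally, if $V$ and $V'$ are conditionally independent given $T$, then the chain rule gives
\begin{equation}\label{eqn:chain}
I(T;V'\mid V)=I(T;V')-I(V;V').
\end{equation}

\section{Bohr sets and their elementary properties}\label{section:Bohr}

For a non-empty set of characters $\Gamma$, put
\[ \Bohr(\Gamma,\rho)=\{x\in G:\abs{\gamma(x)-1}\leq\rho\text{ for all }\gamma\in\Gamma\}. \]
This Bohr set has \emph{rank} $\abs{\Gamma}$ and \emph{radius} $\rho$. If $B=\Bohr(\Gamma,\rho)$ then $B_\delta=\Bohr(\Gamma,\delta\rho)$, so $B_\delta+B_{\delta'}\subset B_{\delta+\delta'}$. We call a Bohr set $B$ of rank $d$ \emph{regular} if its radius lies in $(0,2]$ and
\[ 1-12d\abs{\delta}\leq\abs{B_{1+\delta}}/\abs{B}\leq1+12d\abs{\delta}\qquad\text{for }\abs{\delta}\leq1/12d. \]
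In that case
\begin{equation}\label{eqn:translate}
\norm{\mu_{B+s}-\mu_B}_1\leq24d\delta\qquad\text{for }s\in B_\delta,\ 0\leq\delta\leq1/12d.
\end{equation}

The next two results are quoted in the normalisation of \cite[Sections 4 and 5]{SS}. The first is standard \cite[Section 4.4]{TV}. The second is a case of Sanders's local form of Chang's theorem \cite[Proposition 4.2]{sanders:struct}.

\begin{lemma}\label{lemma:Bohr}
Let $B$ have rank $d$ and radius $\rho\in(0,2]$. Then $\abs{B}\geq(\rho/2\pi)^d\abs{G}$, and $B_\delta$ is regular for some $\delta\in[1/2,1]$.
\end{lemma}

\begin{proposition}[Chang--Sanders]\label{prop:Chang}
Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$. Let $P\subset B$ be non-empty, let $\nu\in(0,1]$, and put $\ell=\log(2\abs{B}/\abs{P})$. Then there is a regular Bohr set $B'\subset B$, of rank at most $d+C\ell$ and radius at least $\rho\nu/Cd^2\ell$, such that $\abs{\gamma(s)-1}\leq\nu$ for all $s\in B'$ and all $\gamma$ in
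\[ \Spec(P)=\{\gamma:\abs{\widehat{\mu_P}(\gamma)}\geq1/2\}. \]
\end{proposition}

An automorphism of $G$ takes a regular Bohr set to a regular Bohr set of the same rank and radius, and commutes with rescaling the radius. We use this for multiplication by an integer $m$ coprime to $\abs{G}$, and for its inverse. Note also that $m\cdot B\subset B_{\abs{m}}$.

\section{Entropic almost-periodicity}\label{section:ap}

Let $X$ and $Y$ be independent $G$-valued random variables. For a further independent variable $T$, define
\[ a(T)=I(T;X+T)+I(T;Y-T). \]
By \eqref{eqn:info}, this is the entropy gained on replacing $X$ and $Y$ by $X+T$ and $Y-T$. The replacement does not change the sum, but it makes the summands dependent. The first lemma provides a fairly uniform $T$ for which the dependence is only quadratic in the gain.

\begin{lemma}\label{lemma:noise}
Let $B\subset G$ be non-empty, let $\Delta,\epsilon>0$, and let $a_0$ be the value of $a$ at the uniform distribution on $B$. Then there is a $B$-valued random variable $T$, independent of $(X,Y)$, such that
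\begin{align}
\log\abs{B}-H(T)&\leq\Delta\log(1+a_0/\epsilon),\label{eqn:cost}\\
I(X+T;Y-T)&\leq a(T)\big(a(T)+\epsilon\big)/\Delta.\label{eqn:dependence}
\end{align}
\end{lemma}

\begin{proof}
The functional
\[ \Phi(T)=\log\abs{B}-H(T)+\Delta\log\big(a(T)+\epsilon\big) \]
is continuous on the compact set of distributions on $B$. Let $T$ minimise it. Comparison with the uniform distribution gives \eqref{eqn:cost}.

Write $a=a(T)$ and $\kappa=I(X+T;Y-T)$. Let $T_v$ have the distribution of $T$ conditioned on $X+T=v$, and let $\E_v$ denote the average over $v$ distributed as $X+T$. Then
\[ \E_vH(T_v)=H(T)-I(T;X+T)\geq H(T)-a. \]
If $X'$ is an independent copy of $X$, two applications of \eqref{eqn:chain} give
\begin{align*}
\E_va(T_v)&=I(T;X'+T\mid X+T)+I(T;Y-T\mid X+T)\\
&=a-I(X+T;X'+T)-\kappa\ \leq\ a-\kappa.
\end{align*}
Each $T_v$ takes values in $B$. Minimality and the concavity of the logarithm therefore give
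\[ 0\leq\E_v\Phi(T_v)-\Phi(T)\leq a+\Delta\log\Big(1-\frac{\kappa}{a+\epsilon}\Big)\leq a-\frac{\Delta\kappa}{a+\epsilon}, \]
which is \eqref{eqn:dependence}.
\end{proof}

If the gain $a(T)$ is very small, then $X$ and $Y$ are themselves almost-periodic.

\begin{lemma}\label{lemma:periods}
Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$. Let $T$ be $B$-valued with $a(T)\leq\epsilon$, where $\epsilon\in(0,1]$, and put $h=1+\log\abs{B}-H(T)$. Then there is a regular Bohr set $B'\subset B$, of rank at most $d+Ch$ and radius at least $\rho\sqrt\epsilon/Cd^2h$, such that
\[ \norm{p_X*\mu_{B'}-p_X}_1\leq10\sqrt\epsilon\quad\text{and}\quad\norm{p_Y*\mu_{B'}-p_Y}_1\leq10\sqrt\epsilon. \]
\end{lemma}

\begin{proof}
Put
\[ \phi(t)=\norm{\sqrt{p_{X+t}}-\sqrt{p_{X+T}}}_2^2+\norm{\sqrt{p_{Y-t}}-\sqrt{p_{Y-T}}}_2^2. \]
By \eqref{eqn:info} and \eqref{eqn:pinsker}, $\E\phi(T)\leq\epsilon$. So $T$ lies in $P=\{t\in B:\phi(t)\leq2\epsilon\}$ with probability at least $1/2$. Conditioning on whether it does so gives
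\[ H(T)\leq\log2+\tfrac12\log\abs{P}+\tfrac12\log\abs{B}, \]
and hence $\log(2\abs{B}/\abs{P})\leq3h$. Let $B'$ be the Bohr set given by Proposition \ref{prop:Chang} with $\nu=\sqrt\epsilon$.

Let $f=\sqrt{p_X}$, so that $\norm{f}_2=1$. For $t,t'\in P$ the triangle inequality gives $\norm{f(\cdot-t)-f(\cdot-t')}_2^2\leq8\epsilon$. Averaging over $t,t'\in P$ and using Parseval's identity, we obtain
\[ 2\,\E_\gamma\abs{\widehat f(\gamma)}^2\big(1-\abs{\widehat{\mu_P}(\gamma)}^2\big)\leq8\epsilon. \]
The characters outside $\Spec(P)$ therefore contribute at most $6\epsilon$ to $\E_\gamma\abs{\widehat f(\gamma)}^2$. It follows that, for $s\in B'$,
\[ \norm{f(\cdot-s)-f}_2^2=\E_\gamma\abs{\widehat f(\gamma)}^2\abs{\gamma(s)-1}^2\leq\epsilon+4\cdot6\epsilon=25\epsilon. \]
By Cauchy--Schwarz,
\[ \norm{p_{X+s}-p_X}_1\leq\norm{f(\cdot-s)-f}_2\,\norm{f(\cdot-s)+f}_2\leq10\sqrt\epsilon. \]
Averaging over $s\in B'$ gives the claim for $X$. The same argument applies to $Y$.
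\end{proof}

\section{Convolutions of sets without density increments}\label{section:mix}

From now on $\eta=10^{-4}$.

\begin{proposition}\label{prop:mix}
There is an absolute constant $C_1$ with the following property. Let $L\geq2$, and put $\Lambda=C_1L\log L$ and $n=C_1L^2$. Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$. Suppose that, for $i=1,2$, the non-empty sets $A_i\subset U_i\subset G$ satisfy the following conditions.
\begin{enumerate}
\item The density $\alpha_i=\abs{A_i}/\abs{U_i}$ is at least $e^{-L}$.
\item $\abs{U_i+B_n}\leq e^\eta\abs{U_i}$.
\item For every integer $r\geq0$, the density of $A_i$ is at most $e^{\eta+r/\Lambda}\alpha_i$ on every translate of every regular Bohr set of rank at most $d+r$ and radius at least $\rho(dL)^{-C_1}$.
\end{enumerate}
Then
\[ \norm{\mu_{A_1}*\mu_{A_2}-\mu_{U_1}*\mu_{U_2}}_1\leq\tfrac1{10}. \]
\end{proposition}

\begin{proof}
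Put $U_i^+=U_i+B_n$, and set
\[ \lambda=200\sqrt L,\qquad\epsilon=(2000\lambda)^{-2}. \]
We take $C_1$ large enough that $n\geq4L/\epsilon+1$.

A \emph{pair of level $j$} is a pair of independent random variables $(X_1,X_2)$ in which $X_i$ is the sum of a uniform element of $A_i$ and an independent $B_j$-valued variable. For $j\leq n$, the \emph{deficit} of such a pair is
\[ D=\sum_{i=1}^2\big(\log\abs{U_i^+}-H(X_i)\big)\geq0. \]
We start at level $0$, with $X_i$ uniform on $A_i$. By (1) and (2) the initial deficit is at most $2(L+\eta)\leq4L$.

\begin{claim}
Let $(X_1,X_2)$ have level $j\leq n-1$ and deficit $D$, where $16\eta<D\leq4L$. Then there is a pair $(X_1',X_2')$ of level $j+1$ whose deficit $D'$ is at most $D-\epsilon$, and for which
\begin{equation}\label{eqn:step}
\norm{p_{X_1'+X_2'}-p_{X_1+X_2}}_1\leq\frac{\sqrt D-\sqrt{D'}}{\lambda}.
\end{equation}
\end{claim}

To prove the claim, apply Lemma \ref{lemma:noise} to $X_1$, $X_2$ and $B$, with $\Delta=16\lambda^2D$. Let $T$ be the resulting variable and write $a=a(T)$. Since $j+1\leq n$, adding an element of $B$ to $X_i$ keeps it in $U_i^+$. Hence $a_0\leq D$ and $a\leq D$, by \eqref{eqn:info}.

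\emph{Case 1: $a\geq\epsilon$.} Let $T'$ be an independent copy of $T$, and put $X_1'=X_1+T$ and $X_2'=X_2-T'$. Then $D'=D-a\leq D-\epsilon$. The distribution of $(X_1',X_2')$ is the product of the marginals of $(X_1+T,X_2-T)$, and the latter pair has sum $X_1+X_2$. By Pinsker's inequality and \eqref{eqn:dependence}, the left-hand side of \eqref{eqn:step} is thus at most
\[ \sqrt{2I(X_1+T;X_2-T)}\leq\frac{2a}{\sqrt\Delta}=\frac{a}{2\lambda\sqrt D}\leq\frac{\sqrt D-\sqrt{D-a}}{\lambda}. \]

\emph{Case 2: $a<\epsilon$.} We apply Lemma \ref{lemma:periods}. By \eqref{eqn:cost} and $D>16\eta$, its parameter $h$ satisfies
\[ h\leq1+16\lambda^2D\log(1+4L/\epsilon)\leq CDL\log L, \]
where $C$ does not depend on $C_1$. If $C_1$ is large enough, the resulting Bohr set $B'\subset B$ therefore has rank at most $d+r$ for an integer $0\leq r\leq\Lambda D/8$. Its radius is at least $\rho/Cd^2L^4\geq\rho(dL)^{-C_1}$.

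Form $X_1'$ and $X_2'$ by adding independent uniform elements of $B'$ to $X_1$ and $X_2$. Since $p_{X_i'}$ is an average of translates of $\mu_{A_i}*\mu_{B'}$, condition (3) gives
\[ \norm{p_{X_i'}}_\infty\leq\norm{\mu_{A_i}*\mu_{B'}}_\infty\leq e^{\eta+r/\Lambda}/\abs{U_i}. \]
Together with (2), this shows that
\[ D'\leq4\eta+2r/\Lambda\leq D/2. \]
In particular $D-D'\geq8\eta\geq\epsilon$, and $\sqrt D-\sqrt{D'}\geq\sqrt D/4\geq1/100$. By Lemma \ref{lemma:periods}, the left-hand side of \eqref{eqn:step} is at most $20\sqrt\epsilon=1/(100\lambda)$. This proves the claim.

We now apply the claim for as long as the deficit exceeds $16\eta$. There are at most $4L/\epsilon$ steps, so the level never exceeds $n-1$. The errors in \eqref{eqn:step} telescope. We end with a pair $(X_1,X_2)$ of deficit at most $16\eta$ such that
\[ \norm{p_{X_1}*p_{X_2}-\mu_{A_1}*\mu_{A_2}}_1\leq\sqrt{4L}/\lambda=0.01. \]
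By Pinsker's inequality,
\[ \norm{p_{X_1}-\mu_{U_1^+}}_1+\norm{p_{X_2}-\mu_{U_2^+}}_1\leq\sqrt{4\cdot16\eta}=0.08. \]
Finally, (2) gives $\norm{\mu_{U_i^+}-\mu_{U_i}}_1\leq2\eta$. The total error is at most $0.09+4\eta<1/10$.
\end{proof}

\section{The density increment argument}\label{section:inc}

Fix an equation \eqref{eqn:gen} with $k\geq4$, and put $q=\abs{c_1\cdots c_k}$.

\begin{theorem}\label{thm:group}
Let $\abs{G}$ be coprime to $q$, and let $L\geq2$. Suppose that $A\subset G$ has density at least $2e^{-L}$ on a translate of a regular Bohr set of rank $d_0$ and radius $\rho_0$. Then the number of solutions to \eqref{eqn:gen} in $A$ is at least
\[ \exp\Big(-C(d_0+L^2\log L)\big(L\log(d_0L)+\log(2/\rho_0)\big)\Big)\abs{G}^{k-1}. \]
\end{theorem}

\begin{proof}
Let $\Lambda$ and $n$ be as in Proposition \ref{prop:mix}. Put $\theta=\eta/10k$ and $\tau=(d_0L)^{-C_2}$, where $C_2$ will be chosen in terms of the equation.

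\emph{Choosing a Bohr set.} For integers $r,j\geq0$, let $M(r,j)$ be the largest density of $A$ on a translate of a regular Bohr set of rank at most $d_0+r$ and radius at least $\tau^j\rho_0$. Choose $(r,j)$ to maximise
\[ \log M(r,j)-r/\Lambda-\theta j, \]
and write $M=M(r,j)$. Since $M\leq1$, comparison with $(0,0)$ shows that
\begin{equation}\label{eqn:budget}
M\geq2e^{-L},\qquad r\leq\Lambda L,\qquad j\leq L/\theta.
\end{equation}
Let the density $M$ be attained on $x_0+B$, where $B$ has rank $d\leq d_0+r$ and radius $\rho\geq\tau^j\rho_0$. Comparison with $(r+r',j+1)$ gives the following for every integer $r'\geq0$.
\begin{itemize}
\item[$(*)$] The density of $A$ is at most $e^{\theta+r'/\Lambda}M$ on every translate of every regular Bohr set of rank at most $d+r'$ and radius at least $\tau\rho$.
\end{itemize}

Put $\delta=\theta/(24kqdn)$. By Lemma \ref{lemma:Bohr} there are $\delta_1,\delta_2,\delta_3\in[\delta/2,\delta]$ for which
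\[ W=B_{\delta_1},\qquad W'=W_{\delta_2},\qquad W''=W'_{\delta_3} \]
are regular. The bound $d\leq d_0+\Lambda L$ does not involve $\tau$, so we may fix $C_2$ large enough that
\begin{equation}\label{eqn:tau}
(\delta/2)^3(dL)^{-C_1}\geq\tau.
\end{equation}

\emph{Choosing a centre.} Let $V_i=(q/c_i)\cdot W$ for $i=1,3$, and let $V_i=(q/c_i)\cdot W'$ for the other $i$. These are regular Bohr sets of rank $d$ and radius at least $\tau\rho$, and all lie in $B_{q\delta}$. Write $\alpha_i(x)$ for the density of $A$ on $x+V_i$.

Each element of $x_0+B$ lies in $x+V_i$ for exactly $\abs{V_i}$ values of $x$, all of which belong to $x_0+B_{1+q\delta}$. By regularity $\abs{B_{1+q\delta}}\leq(1+\theta)\abs{B}$. The average of $\alpha_i(x)$ over $x\in x_0+B_{1+q\delta}$ is therefore at least $(1-\theta)M$. So we may fix an $x$ with
\[ \alpha_1(x)+\cdots+\alpha_k(x)\geq k(1-\theta)M. \]
By $(*)$, no term exceeds $(1+2\theta)M$. Hence, for every $i$,
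\begin{equation}\label{eqn:dense}
\alpha_i(x)\geq(1-3k\theta)M\geq e^{-\eta/2}M\geq e^{-L}.
\end{equation}

\emph{Applying Proposition \ref{prop:mix}.} Put $U=q\cdot W$ and $U'=q\cdot W'$, and define
\[ A_i=c_i\cdot\big((A-x)\cap V_i\big). \]
Then $A_i$ is a subset of density $\alpha_i(x)$ in $U$ if $i=1,3$, and in $U'$ otherwise.

We apply the proposition to $(A_1,A_2)$ and to $(A_3,A_4)$, with ambient sets $(U,U')$ and Bohr set $q\cdot W''$. Condition (1) is \eqref{eqn:dense}. Condition (2) follows from the regularity of $U$ and $U'$, because $12dn\delta\leq\eta$. For (3), let $B'$ be one of the Bohr sets appearing there, of rank at most $d+r'$. By \eqref{eqn:tau} its radius is at least $\tau\rho$. The density of $A_i$ on a translate of $B'$ is at most the density of $A$ on a translate of $c_i^{-1}\cdot B'$. By $(*)$ and \eqref{eqn:dense}, this is at most
\[ e^{\theta+r'/\Lambda}M\leq e^{\eta+r'/\Lambda}\alpha_i(x), \]
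as required. Thus $\mu_{A_1}*\mu_{A_2}$ and $\mu_{A_3}*\mu_{A_4}$ are both within $1/10$ of $\mu_U*\mu_{U'}$ in $L^1$.

\emph{Counting.} Let $F_1=\mu_{A_1}*\mu_{A_2}$ and $F_2=\mu_{A_3}*\cdots*\mu_{A_k}$. Each is within $1/10$ of an average of translates of $\mu_U$ by elements of $U_{k\delta}$. By \eqref{eqn:translate},
\[ \norm{F_1-\mu_U}_1\leq\tfrac15\quad\text{and}\quad\norm{F_2-\mu_U}_1\leq\tfrac15. \]
So each $F_i$ is smaller than $1/(2\abs{U})$ on at most $\tfrac25\abs{U}$ points of $U$. Since $U=-U$, there are at least $\tfrac15\abs{U}$ elements $u\in U$ for which $F_1(u)$ and $F_2(-u)$ are both at least $1/(2\abs{U})$. Therefore $F_1*F_2(0)\geq1/(20\abs{U})$.

By translation invariance, every solution to $u_1+\cdots+u_k=0$ with $u_i\in A_i$ gives a different solution $x_i=x+c_i^{-1}u_i$ to \eqref{eqn:gen} in $A$. The number of solutions is thus at least
\[ \frac{\abs{A_1}\cdots\abs{A_k}}{20\abs{U}}\geq\tfrac1{20}e^{-kL}\abs{W'}^{k-1}. \]
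Lemma \ref{lemma:Bohr} gives $\abs{W'}\geq(\tau^{j+1}\rho_0/2\pi)^{d_0+r}\abs{G}$, and the theorem follows from \eqref{eqn:budget}.
\end{proof}

\section{Solution-free subsets of boxes}\label{section:boxes}

\subsection*{Upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $S=\sum_i\abs{c_i}$ and take a prime $p$ with $SN<p\leq2SN$. Regard $A$ as a subset of $G=(\Z/p\Z)^d$. This creates no new solutions, and $\abs{G}$ is coprime to $q$.

Let $B$ be a regular Bohr set on the $d$ coordinate characters, with radius $\rho_0\in[1/(4Sd),1/(2Sd)]$. Since $\abs{e^{2\pi it/p}-1}\geq4\abs{t}/p$ for $\abs{t}\leq p/2$, we have $B\subset[-N/4d,N/4d]^d$. Hence
\[ \abs{[N]^d+B}\leq(1+1/2d)^dN^d\leq2N^d. \]
By averaging, $A$ has density at least $\alpha/2\geq2e^{-L}$ on some translate of $B$. The result now follows from Theorem \ref{thm:group}, since $\log(2/\rho_0)\leq C\log(dL)$ and $\abs{G}\geq N^d$.
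\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\ell=\log N$, and note that $\log\ell\geq1$. Let $A$ have density $\alpha>0$, and put $L=\log(8/\alpha)$. We must show that
\begin{equation}\label{eqn:goal}
L\geq c\min\big\{\ell/\log\ell,\ (d\ell)^{1/3}/(\log\ell)^{2/3}\big\}.
\end{equation}
For $d\geq\ell^2$ the minimum is attained by the first term. Fixing some coordinates of $A$ in the most popular way gives a solution-free set of density at least $\alpha$ in any lower dimension. We may therefore assume that $d\leq\lceil\ell^2\rceil$. We may also assume that $L\leq\ell$, and then $\log(dL)\leq C\log\ell$.

At most $k^2N^{(k-2)d}$ solutions in $[N]^d$ have two equal variables. Comparing this with Theorem \ref{thm:count}, we get
\[ d\ell\leq CdL\log\ell+CL^3(\log\ell)^2. \]
One of the two terms on the right is at least $d\ell/2$, which gives \eqref{eqn:goal}.
\end{proof}

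Corollary \ref{cor:ints} and the upper bound in Corollary \ref{cor:high} are special cases.

\subsection*{Spheres and shells}

The lower bound in Corollary \ref{cor:high}, and the near-optimality of Theorem \ref{thm:count}, come from Behrend's construction \cite{behrend}.

\begin{proposition}\label{prop:spheres}
We have $\delta(N,d)\geq1/(dN^2)$. Moreover, for $N^{-2}\leq\alpha\leq1$ there is a subset of $[N]^d$ of density at least $\alpha$ with at most $(C\alpha)^dN^{3d}$ solutions to $x+y+z=3w$.
\end{proposition}

\begin{proof}
If $x+y+z=3w$, then in the Euclidean norm
\begin{equation}\label{eqn:convex}
\abs{x-w}^2+\abs{y-w}^2+\abs{z-w}^2=\abs{x}^2+\abs{y}^2+\abs{z}^2-3\abs{w}^2.
\end{equation}
So a level set of $\abs{x}^2$ has only constant solutions, and there are at most $dN^2$ level sets in $[N]^d$. This proves the first claim.

For the second, split $[0,dN^2]$ into $\lfloor1/\alpha\rfloor$ equal intervals. Let $A$ consist of the points of $[N]^d$ for which $\abs{x}^2$ lies in the most popular interval. By \eqref{eqn:convex}, any solution in $A$ has $x$ and $y$ within distance $R=N\sqrt{6\alpha d}$ of $w$. Since $R\geq\sqrt d$, a ball of radius $R$ contains at most $(CR/\sqrt d)^d$ lattice points. There are therefore at most $N^d(C\alpha N^2)^d$ solutions.
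\end{proof}

\section{Concluding remarks}\label{section:remarks}

\subsection*{Behrend's exponent}
The correct exponent for $x+y+z=3w$ in $[N]$ is now known to lie between $1/3$ and $1/2$, and we leave its value open. By \eqref{eqn:digits}, a positive answer to the following question would show that it is $1/2$.

\begin{question}
Does the upper bound in Corollary \ref{cor:high} already hold for $d\geq(\log N)^{1+o(1)}$?
\end{question}

The threshold $(\log N)^2$ comes from the total rank $L^2\log L$ in \eqref{eqn:budget}. Hosseini, Kelley and Lovett \cite[Theorem 4]{HKL} show that, in $\F_2^n$, codimension of order $L^2$ can be necessary for the $L^1$-almost-periodicity of a two-fold convolution. This does not rule out more efficient density increments, but it suggests that finding them will need a further idea.

\subsection*{A power saving}
The factor $\log\log N$ in Corollary \ref{cor:high} arises because each constant-factor increment may shrink the radius by a power of $dL$. Removing it would show that $\delta(N,d)=N^{-\Theta(1)}$ in that range.

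\end{document}
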